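\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\OO{\mathcal O}
\def\mm{\mathfrak m}
\def\Tr{\operatorname{Tr}}
\def\ord{\operatorname{ord}}
\def\Hom{\operatorname{Hom}}
\def\Pic{\operatorname{Pic}}
\def\Proj{\operatorname{Proj}}
\def\Spec{\operatorname{Spec}}

\begin{document}

\title[Totally invariant subvarieties]{Linearity and finiteness theorems for totally invariant subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

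\begin{abstract}
The linearity conjecture for endomorphisms of complex projective space is proved in every dimension and codimension: a totally invariant subvariety of an endomorphism of degree at least two is a linear subspace.
Moreover, all such subvarieties are coordinate subspaces for a single choice of homogeneous coordinates.
This is deduced from a theorem on arbitrary int-amplified endomorphisms of smooth projective varieties, namely that totally invariant subvarieties have smooth branches and that totally invariant divisors have normal crossings.
A bound on the number of totally invariant subvarieties, independent of the endomorphism, and an application to toric varieties are also given.
The proof has parallels with that of the Jouanolou-Hrushovski-Ghys theorem on invariant hypersurfaces of foliations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

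\noindent
A rational map of the Riemann sphere of degree at least two has at most two points with finite backward orbit, and these can be placed at $0$ and $\infty$.
In higher dimension their role is played by the {\em totally invariant} algebraic sets, those $Z$ with $f^{-1}(Z)=Z$.
Call an irreducible closed subvariety {\em exceptional} if it is totally invariant under some iterate of $f$.
If $f:\PP^n\to\PP^n$ is given by forms of degree $q\geq2$, then the iterated preimages of a point equidistribute towards the equilibrium measure exactly when the point lies on no proper exceptional subvariety~\cite{BD,DS}.
The {\em linearity conjecture}, which grew out of the work of Forn\ae ss and Sibony~\cite{FS}, predicts that every exceptional subvariety is a linear subspace.
In low dimension one has the following.

\begin{theorem}[Forn\ae ss-Sibony~\cite{FS}, Cerveau-Lins Neto~\cite{CLN}, H\"oring~\cite{Ho}]
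If $n\leq 3$, every exceptional hypersurface of an endomorphism of $\PP^n$ of degree at least two is a hyperplane.
\end{theorem}

\noindent
In arbitrary dimension the conjecture is known for smooth hypersurfaces~\cite{CLN,Be} and for hypersurfaces with isolated singularities~\cite{Ma}.
A general proof was announced in~\cite{BCS}, but it is incomplete; see~\cite{Ho}.
To our knowledge the conjecture has remained open both for general hypersurfaces and in higher codimension.
There is also the question of how many exceptional subvarieties there can be.
For points of $\PP^2$, Amerik and Campana~\cite{AC} obtained the bound nine, while the power maps have three.
We settle both matters.

\begin{customthm}{A}
Suppose $f$ is an endomorphism of $\PP^n_\CC$ of degree at least two.
There are homogeneous coordinates in which every exceptional subvariety of $f$ is a coordinate subspace.
In particular the exceptional subvarieties are linear, and at most $\binom{n+1}{j+1}$ of them have dimension $j$.
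\end{customthm}

\noindent
This appears below as Theorems~\ref{linear} and~\ref{coordinate}.
The power maps attain all the bounds at once.

There is a related finiteness theorem for foliations.

\begin{theorem}[Jouanolou-Hrushovski-Ghys, see~{\cite[Theorem~2.1]{FM}}]
A holomorphic foliation of any codimension on a compact complex manifold either has a meromorphic first integral or has only finitely many invariant irreducible hypersurfaces.
\end{theorem}

\noindent
In the proof given by Freitag and Moosa, invariance is used to make a differential form holomorphic.
If $\omega$ defines the foliation and $h=0$ is invariant, then $\omega\wedge dh/h$ has no pole.
Up to an obstruction in an $H^1$, the invariant hypersurfaces can then be compared inside a finite dimensional space of twisted holomorphic forms, and exterior algebra does the rest.
An analogue for self-maps, again in codimension one, is due to Cantat~\cite{Ca}; see also~\cite{BMT}.

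We use no theorem of~\cite{FM}, but our argument has a similar shape, now in every codimension.
The forms to be made holomorphic are those of top degree on a resolution of an exceptional subvariety.
In $\S$\ref{section-extension} we show that they are locally restrictions of holomorphic forms on the ambient variety.
The natural setting is that of {\em int-amplified} endomorphisms in the sense of Meng~\cite{Me}: surjective endomorphisms $f$ such that $f^*H-H$ is ample for some ample divisor $H$.
These include the {\em polarized} ones, for which $f^*H\sim qH$ with $q\geq 2$.
The extension property turns out to leave almost no room for singularities.

\begin{customthm}{B}
Suppose $f$ is an int-amplified endomorphism of a smooth complex projective variety $X$, and $Z$ is a finite union of exceptional subvarieties of dimension $j$.
Then at every $p\in Z$ the branches of $Z$ are smooth, and their tangent spaces determine linearly independent lines in $\bigwedge^jT_pX$.
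In particular, every reduced totally invariant divisor has normal crossings.
\end{customthm}

\noindent
This is Theorem~\ref{branches}.
For divisors, the closest earlier result we know is that of Broustet and H\"oring~\cite{BH}, who show for polarized $f$ that $(X,Z)$ is log canonical.
That gives normal crossings only in codimension two.
Linearity follows by applying Theorem~B at the vertex of a cone.
The same device shows that the exceptional subvarieties of a polarized endomorphism of a smooth projective toric variety are orbit closures, up to an automorphism (Theorem~\ref{toric}).

Counting inside a space of global forms gives the following, which is Theorem~\ref{count}.

\begin{customthm}{C}
Suppose $X$ is a smooth complex projective variety and $L$ is a very ample line bundle on $X$.
An int-amplified endomorphism of $X$ has at most $h^0(X,\Omega^j_X\otimes L^{j+1})$ exceptional subvarieties of dimension $j$.
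\end{customthm}

\noindent
Finiteness was known~\cite{DS,MZ}.
The point here is the explicit bound, which does not depend on $f$ and is sharp for $\PP^n$.

Several tools are borrowed.
Splitting the pull-back of forms by the trace, in order to kill cohomology, is the method by which Kawakami and Totaro~\cite{KT} proved Bott vanishing for varieties with int-amplified endomorphisms.
Totaro~\cite{To} extended it to logarithmic forms along a totally invariant divisor.
We recall what we need of it in $\S$\ref{section-trace}.
Following log discrepancies of valuations under iteration is familiar from the work of Favre and Jonsson~\cite{FJ}.
The appendix relies on the Skoda complexes of~\cite[$\S$9.6]{La}, and its smoothness criterion is in the spirit of Ishii's work on Mather discrepancies~\cite{Is}.

We do not treat positive characteristic, where the Frobenius map shows that some hypothesis on $f$ is needed.
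Nor do we claim, for general $X$, a simultaneous local normal form for exceptional subvarieties of different dimensions.

\bigskip
\section{An exposition of the trace method}
\label{section-trace}

\noindent
Varieties are irreducible and defined over $\CC$, points are closed, and inverse images of closed sets are taken set-theoretically.
The material of this section is essentially known.

\subsection{Total invariance and degrees}

\begin{lemma}
\label{components}
Suppose $g$ is a finite surjective self-map of a normal variety, and $\Sigma$ is a closed set with $g^{-1}(\Sigma)\subseteq\Sigma$.
Then $\Sigma$ is totally invariant and its irreducible components are exceptional.
\end{lemma}

\begin{proof}
The descending chain $g^{-\ell}(\Sigma)$ stabilises, so $g^{-1}(\Sigma)=\Sigma$ by surjectivity.
Hence $g(\Sigma)=\Sigma$ and $g$ permutes the components.
Passing to an iterate, assume that it maps each component onto itself.
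Let $Y$ be a component of $\Sigma$ and $Y'$ a component of $g^{-1}(Y)$.
By going-down, $g(Y')=Y$.
If $Y''$ is a component of $\Sigma$ containing $Y'$, then $Y\subseteq g(Y'')=Y''$.
So $Y'\subseteq Y''=Y$.
\end{proof}

For the applications we need to allow open varieties.

\medskip
{\em Until the end of $\S$\ref{section-branches}, $\overline f$ is an int-amplified endomorphism of a projective variety $\overline X$, the nonempty open set $X\subseteq\overline X$ is smooth and satisfies $\overline f^{-1}(X)=X$, and $f:X\to X$ is the restriction of $\overline f$.}

\medskip
So $f$ is finite, flat and surjective, and the assumptions pass to iterates.
Fix an ample $H$ and a rational $\delta>0$ such that $\overline f^*H-(1+\delta)H$ is nef, and put $H_\ell:=(\overline f^\ell)^*H$.
By induction,
\begin{equation}
\label{growth}
H_\ell-(1+\delta)^\ell H\ \text{ is nef for all }\ell\geq 0.
\end{equation}

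\begin{lemma}[cf.~\cite{Me}]
\label{degrees}
If $W\subsetneq Y$ are totally invariant subvarieties of $X$, then $\deg(f|_W)<\deg(f|_Y)$.
\end{lemma}

\begin{proof}
Replace $W$ and $Y$ by their closures in $\overline X$, of dimensions $w<j$.
For a fixed large $m$, intersecting $Y$ with $j-w$ general members of $|mH|$ that contain $W$ gives an effective $w$-cycle having $W$ as a component.
Together with~(\ref{growth}) this yields
\begin{align*}
\deg(f|_Y)^\ell\,(H^j\cdot Y)=H_\ell^j\cdot Y
&\geq(1+\delta)^{\ell(j-w)}\,H_\ell^w\cdot H^{j-w}\cdot Y\\
&\geq(1+\delta)^{\ell(j-w)}m^{w-j}\deg(f|_W)^\ell\,(H^w\cdot W).
\end{align*}
Take $\ell$th roots and let $\ell\to\infty$.
\end{proof}

\subsection{Forms and traces}
For a variety $Y$ of dimension $j$, we write
$$\omega_Y:=\pi_*\Omega^j_{\widehat Y},$$
where $\pi:\widehat Y\to Y$ is a resolution.
This is the Grauert-Riemenschneider sheaf.
It is coherent, does not depend on $\pi$, and is the direct image of the corresponding sheaf on the normalisation.
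Its sections over $U$ are the rational $j$-forms that are regular along every prime divisor over $U$.

A {\em divisorial valuation} is one of the form $\nu=c\ord_E$, where $c$ is a positive integer and $E$ is a prime divisor on a normal variety birational to $Y$.
For a nonzero rational $j$-form $\alpha$, set
$$A_\nu(\alpha):=c\,(1+\ord_E\alpha).$$
If $g:Y'\to Y$ is dominant and generically finite, and $\nu$ is divisorial on $Y'$, then $g_*\nu:=\nu\circ g^*$ is divisorial on $Y$.
The Hurwitz formula says that
\begin{equation}
\label{hurwitz}
A_\nu(g^*\alpha)=A_{g_*\nu}(\alpha).
\end{equation}

Suppose $g:Y'\to Y$ is finite and surjective.
The {\em trace} $\Tr_g\beta$ of a rational form $\beta$ on $Y'$ is the sum of its pull-backs under the local inverse branches of $g$.
It is a rational form on $Y$, and $\Tr_g(\beta\wedge g^*\alpha)=\Tr_g(\beta)\wedge\alpha$.
When $Y$ and $Y'$ are smooth, the trace of a regular form is regular~\cite{Gr}.
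Applying this at the generic points of divisors over $Y$, we get a map $\Tr_g:g_*\omega_{Y'}\to\omega_Y$.
There is also the pull-back $g^*:\omega_Y\to g_*\omega_{Y'}$.

The next lemma is where total invariance enters.
It is a case of the fact that differential forms admit transfers~\cite{LW}, and we include a proof.

\begin{lemma}
\label{restrict}
Suppose $Y\subseteq X$ is a totally invariant subvariety, and set $e:=\deg f/\deg(f|_Y)$.
If $U\subseteq X$ is open and $\beta$ is a regular form of any degree on $f^{-1}(U)$, then, as rational forms on $Y$,
$$(\Tr_f\beta)|_Y=e\Tr_{f|_Y}(\beta|_Y).$$
\end{lemma}

\begin{proof}
Let $\pi:\widehat X\to X$ be a resolution of the normalisation of $X$ in a Galois closure of $f$.
There are $d=\deg f$ morphisms $s_1,\dots,s_d:\widehat X\to X$ with $fs_i=\pi$, and
\begin{equation}
\label{galois}
\pi^*\Tr_f\beta=\sum_is_i^*\beta
\end{equation}
as regular forms on $\pi^{-1}(U)$.
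For general $z\in\widehat X$, and hence by continuity for all $z$, the points $s_i(z)$ list the fibre of $f$ over $\pi(z)$ with multiplicities.

Choose a subvariety $\widehat Y\subseteq\widehat X$ with $\pi(\widehat Y)=Y$.
Since $f^{-1}(Y)=Y$, each $s_i$ maps $\widehat Y$ into $Y$, and the multiplicity of $f$ at a general point of $Y$ is $e$.
So near a general point of $\widehat Y$, each $s_i|_{\widehat Y}$ is the composite of $\pi$ with a local inverse branch of $f|_Y$, and every branch occurs $e$ times.
Restricting~(\ref{galois}) to $\widehat Y$ therefore gives the pull-back of the required identity.
Pull-back by the dominant map $\widehat Y\to Y$ is injective on rational forms.
\end{proof}

\bigskip
\section{Extending differential forms}
\label{section-extension}

\noindent
A map need not contract towards a totally invariant point.
For instance, the point $[0:0:1]$ is totally invariant under $[\lambda xz^{q-1}+y^q:x^q:z^q]$, and $\lambda$ is an eigenvalue of the derivative there.
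So the pull-backs of a function vanishing at such a point need not vanish to high order.
Our first observation is that the pull-backs of forms of top degree do.

If a variety $W$ is defined over a countable algebraically closed field $k_0\subseteq\CC$, we call a point of $W$ {\em generic} if it lies on no proper subvariety defined over $k_0$.
Any two generic points are conjugate under $\operatorname{Aut}(\CC/k_0)$.

\begin{proposition}
\label{nilpotent}
Suppose $g$ is a finite surjective self-map of a normal variety $Y$, and $W\subsetneq Y$ is a totally invariant subvariety with $\deg(g|_W)<\deg g$, all defined over $k_0$.
Let $b\geq1$.
Then for all sufficiently large $\ell$ and all generic $p\in W$,
$$(g^\ell)^*\omega_{Y,g^\ell(p)}\subseteq\mm_p^b\,\omega_{Y,p}.$$
\end{proposition}

\begin{proof}
By conjugacy it is enough to treat one generic point $p$.
Let $(R,\mm)$ be the local ring of $Y$ at $p$.

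We first note that $g$ is ramified at $p$, meaning that $g^*\mm_{g(p)}$ does not generate $\mm$.
The fibre of $g$ over $g(p)$ consists of $\deg(g|_W)$ generic points of $W$.
If $g$ were unramified at one of them it would be so at all of them.
It would then be \'etale there, as $Y$ is normal, and the fibre would have $\deg g$ points.
This contradicts the hypothesis.

Since $g(p)$ is also generic in $W$, there is $\sigma\in\operatorname{Aut}(\CC/k_0)$ with $\sigma(p)=g(p)$.
Then $\sigma^\ell(p)=g^\ell(p)$ for all $\ell$.
Write $h^\sigma$ for the result of applying $\sigma$ to the coefficients of $h$.
The formula $\varphi(h):=g^*(h^\sigma)$ defines a $\sigma$-semilinear local endomorphism of $R$, and $\varphi^\ell(h)=(g^\ell)^*(h^{\sigma^\ell})$.

By Fitting's lemma, each of the finite dimensional spaces $R/\mm^k$ is a direct sum $N_k\oplus U_k$ of $\varphi$-stable subspaces, with $\varphi$ nilpotent on $N_k$ and bijective on $U_k$.
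The projections $R/\mm^{k+1}\to R/\mm^k$ respect these decompositions, so they map $N_{k+1}$ onto $N_k$.
Also $N_2\neq 0$, because $g$ is ramified at $p$.
Passing to the limit, we find a nonzero $u$ in the completion $\widehat R$ such that
$$\varphi^\ell(u)\in\mm^{k_\ell}\widehat R\quad\text{ with }k_\ell\to\infty.$$

Let $\epsilon>0$ be given by Lemma~\ref{integrable} for $p$ and $u$.
Applying $\sigma^\ell$, we see that the same $\epsilon$ works for the point $g^\ell(p)$ and the formal function $u^{\sigma^\ell}$.
Let $E$ be any prime divisor over $Y$ with centre $p$, and put $\nu=\ord_E$.
The valuation $\mu=(g^\ell)_*\nu$ has centre $g^\ell(p)$.
So by~(\ref{hurwitz}), every nonzero $\alpha\in\omega_{Y,g^\ell(p)}$ satisfies
$$1+\ord_E\big((g^\ell)^*\alpha\big)=A_\mu(\alpha)\geq\epsilon\,\mu(u^{\sigma^\ell})=\epsilon\,\nu(\varphi^\ell(u))\geq\epsilon k_\ell.$$
Now use the notation of Fact~\ref{skoda}, with $\mathfrak a=\mm$.
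For large $\ell$ the inequality puts $(g^\ell)^*\alpha$ in $M_{b+j-1}$, where $j=\dim Y$.
That module is contained in $\mm^b\omega_{Y,p}$.
\end{proof}

\begin{theorem}
\label{extension}
Suppose $Y_1,\dots,Y_r$ are distinct exceptional subvarieties of $X$ of dimension $j$.
Then the restriction map of sheaves
$$\rho:\Omega^j_X\longrightarrow\omega:=\bigoplus_{i=1}^r\omega_{Y_i}$$
is surjective.
\end{theorem}

\begin{proof}
We are free to replace $f$ by an iterate, so assume that each $Y_i$ is totally invariant.
Put $e_i:=\deg f/\deg(f|_{Y_i})$ and
$$\tau:=\bigoplus_i e_i\Tr_{f|_{Y_i}}:f_*\omega\to\omega.$$
This map is $\OO_X$-linear.
By Lemma~\ref{restrict} we have $\tau\circ\rho=\rho\circ\Tr_f$, and
\begin{equation}
\label{projection}
\tau(h\,f^*\alpha)=\Tr_f(h)\,\alpha
\end{equation}
for functions $h$ and sections $\alpha$ of $\omega$.
So the image $Q$ of $\rho$ satisfies $\tau(f_*Q)\subseteq Q$.
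Let $T:=\omega/Q$ and let $\Sigma$ be its support.
It is contained in the singular locus of $\bigcup Y_i$, and we must show that it is empty.

We claim that $f^{-1}(\Sigma)\subseteq\Sigma$.
Suppose $x\notin\Sigma$, and let $U$ be an affine neighbourhood of $y=f(x)$.
Choose a function $h$ on $f^{-1}(U)$ that annihilates $T$, is nonzero at $x$, and vanishes at the other points of $f^{-1}(y)$.
For $\alpha\in\omega(U)$, the form $h\,f^*\alpha$ is a section of $Q$.
Hence $\Tr_f(h)$ annihilates $T$ on $U$, by~(\ref{projection}).
The value of $\Tr_f(h)$ at $y$ is a positive multiple of $h(x)$.
So $y\notin\Sigma$, proving the claim.

Suppose now that $\Sigma$ has an irreducible component $W$.
Let $\eta:\widetilde Z\to X$ be the normalisation of $\bigcup Y_i$, and let $\widetilde f$ be the lift of $f$ to $\widetilde Z$.
By Lemma~\ref{components}, after passing to an iterate, $W$ is totally invariant under $f$ and each component of $\eta^{-1}(W)$ is totally invariant under $\widetilde f$.
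Let $\widetilde W$ be a component that dominates $W$, lying on the normalisation $\widetilde Y_i$ of $Y_i$.
Then $W\subsetneq Y_i$, and by Lemma~\ref{degrees}
$$\deg(\widetilde f|_{\widetilde W})=\deg(f|_W)<\deg(f|_{Y_i})=\deg(\widetilde f|_{\widetilde Y_i}).$$
So Proposition~\ref{nilpotent} applies to each such $\widetilde W$.

Take $k_0$ to be a field of definition for all these data.
Let $I$ be the ideal of $W$, and choose $a$ such that $I^aT_p=0$ for generic $p\in W$.
Every point $\widetilde p$ above such a $p$ is generic on one of the $\widetilde W$.
Choose $b$ such that $\mm_{\widetilde p}^b\subseteq\mm_p^a\OO_{\widetilde p}$ for all these points.
By Proposition~\ref{nilpotent} there is an iterate, which we again call $f$, such that
\begin{equation}
\label{small}
f^*\omega_{f(p)}\subseteq\mm_p^a\,\omega_p\quad\text{ for all generic }p\in W.
\end{equation}

Fix a generic $y\in W$.
Each $p\in f^{-1}(y)$ is a generic point of $W$, so $f|_W$ is \'etale at $p$.
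Thus $\mm_p=I_p+\mm_y\OO_p$, and $\mm_p^a\subseteq I_p^a+\mm_y\OO_p$.
It follows from~(\ref{small}) that, for $\alpha\in\omega_y$, the form $f^*\alpha$ lies in $Q_p+\mm_y\omega_p$ at every $p\in f^{-1}(y)$.
That is,
$$f^*\alpha\in(f_*Q)_y+\mm_y(f_*\omega)_y.$$
Applying $\tau$ gives $(\deg f)\,\alpha\in Q_y+\mm_y\omega_y$.
By Nakayama's lemma $T_y=0$, contradicting $y\in\Sigma$.
\end{proof}

\bigskip
\section{Smoothness and finiteness of exceptional subvarieties}
\label{section-branches}

\noindent
We now read Theorem~\ref{extension} first at a point, and then globally.

\begin{theorem}
\label{branches}
Suppose $Z\subseteq X$ is a finite union of exceptional subvarieties of dimension $j$, with normalisation $\eta:\widetilde Z\to X$.
Then $\widetilde Z$ is smooth and $\eta$ is an immersion.
For each $p\in Z$, the lines
$$\textstyle\bigwedge^jd\eta(T_{\widetilde p}\widetilde Z)\subseteq\bigwedge^jT_pX,\qquad \widetilde p\in\eta^{-1}(p),$$
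are linearly independent.
If $Z$ is a divisor, it has normal crossings.
\end{theorem}

\begin{proof}
The case $j=0$ is trivial, so let $j\geq1$.
Let $x_1,\dots,x_n$ be local coordinates on $X$ at $p$, and let $\widetilde p\in\eta^{-1}(p)$.
By Theorem~\ref{extension}, the $j$-fold wedge products of the $dx_i$ generate the stalk of $\omega_{\widetilde Z}$ at $\widetilde p$.
By Lemma~\ref{criterion}, $\widetilde Z$ is smooth at $\widetilde p$ and the $x_i$ generate $\mm_{\widetilde p}$.
This is the first assertion.

It follows that the fibre of $\eta_*\omega_{\widetilde Z}$ at $p$ is $\bigoplus_{\widetilde p}\bigwedge^jT^*_{\widetilde p}\widetilde Z$.
By Theorem~\ref{extension} again, $\bigwedge^jT_p^*X$ maps onto this sum.
Dualising gives the independence.
When $j=n-1$, it says that the local equations of the branches have independent differentials at $p$, so they are part of a system of analytic coordinates.
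\end{proof}

\begin{theorem}
\label{count}
Suppose $X$ is projective and $L$ is very ample on $X$.
Then $f$ has at most $h^0(X,\Omega^j_X\otimes L^{j+1})$ exceptional subvarieties of dimension $j$.
\end{theorem}

\begin{proof}
Let $Y_1,\dots,Y_r$ be distinct ones, which we may assume to be totally invariant.
Let $K$ be the kernel of $\rho$, and put $B:=L^{j+1}$.
Pull-back preserves $K$, and so does the trace, by Lemma~\ref{restrict}.
Hence $K$ is a direct summand of $f^\ell_*K$ for every $\ell$.
By the projection formula, $H^1(X,K\otimes B)$ embeds in $H^1(X,K\otimes(f^\ell)^*B)$.

By~(\ref{growth}), for any given $m$ the class $(f^\ell)^*B-mH$ is nef once $\ell$ is large.
So the second group is zero for large $\ell$, by Fujita's vanishing theorem~\cite[Theorem~1.4.35]{La}.
Thus $H^1(X,K\otimes B)=0$, and Theorem~\ref{extension} gives a surjection
$$H^0(X,\Omega_X^j\otimes B)\longrightarrow\bigoplus_{i=1}^rH^0(Y_i,\omega_{Y_i}\otimes B).$$
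Each summand is nonzero: pull back a generator of $\Omega^j_{\PP^j}(j+1)\cong\OO_{\PP^j}$ along a finite linear projection $Y_i\to\PP^j$.
\end{proof}

\bigskip
\section{Applications}

\noindent
We give three applications, all by way of cones.
The first proves the linearity conjecture, the second completes the proof of Theorem~A, and the third concerns toric varieties.

\subsection{Exceptional subvarieties of projective space are linear}
Let $S=\CC[x_1,\dots,x_N]$ be graded by positive weights, and let $V=\Spec S$.
Suppose $F:V\to V$ is finite and $F^*$ multiplies degrees by $q\geq2$.
Adjoin a variable $t$ of weight one and send it to $t^q$.
This extends $F$ to a polarized endomorphism of $\Proj S[t]$ under which the open set $V$ is totally invariant.
So the results above apply to $F$.

\begin{corollary}
\label{cone}
Every homogeneous exceptional subvariety of $F$ is smooth at the origin.
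The reduced equations of distinct homogeneous exceptional hypersurfaces have linearly independent differentials at the origin.
\end{corollary}

\begin{proof}
Let $Y$ be homogeneous and exceptional.
The normalisation of its coordinate ring is a nonnegatively graded domain whose degree zero part is $\CC$.
So there is just one point of the normalisation above the origin.
By Theorem~\ref{branches}, the normalisation is smooth and maps isomorphically to $Y$ near that point.
The second statement is the normal crossings assertion of the same theorem.
\end{proof}

\begin{theorem}
\label{linear}
Suppose $f$ is an endomorphism of $\PP^n$ of degree at least two.
Then every exceptional subvariety of $f$ is linear, and at most $\binom{n+1}{j+1}$ of them have dimension $j$.
\end{theorem}

\begin{proof}
Lift $f$ to a homogeneous polynomial self-map $F$ of $V=\CC^{n+1}$.
It is finite because $F^{-1}(0)=\{0\}$.
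The cone over an exceptional subvariety of $f$ is exceptional for $F$, so it is smooth at its vertex by Corollary~\ref{cone}.
A cone that is smooth at its vertex coincides with its tangent space there.
The bound is Theorem~\ref{count}, since $h^0(\PP^n,\Omega^j(j+1))=\binom{n+1}{j+1}$.
\end{proof}

\subsection{They are simultaneously coordinate subspaces}
We keep $f$, $F$ and $V=\CC^{n+1}$ as in the last proof.
The module $\Omega^j_S$ of polynomial $j$-forms is graded by giving each $x_i$ and each $dx_i$ degree one.
Call a graded submodule {\em stable} if it is preserved by both $F^*$ and $\Tr_F$.
Sums and intersections of stable submodules are stable.

\begin{lemma}
\label{graded}
Suppose $j\geq1$ and $M\subsetneq M'$ are stable submodules of $\Omega^j_S$.
Then $M'/M$ has Krull dimension at least $j$.
\end{lemma}

\begin{proof}
Put $Q:=M'/M$, and let $\mm$ be the ideal of the origin.
The $S$-linear map $F^*:Q\to F_*Q$ has the left inverse $\Tr_F/\deg F$, and it multiplies degrees by $q$.
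As $F^{-1}(0)=\{0\}$, it induces injections of local cohomology
$$H^i_\mm(Q)_k\hookrightarrow H^i_\mm(Q)_{qk}.$$
These groups vanish for large $k$, and hence for all $k\geq1$.
By the Grothendieck-Serre formula, the Hilbert function of $Q$ agrees with its Hilbert polynomial for all $k\geq1$.

Now $Q_k=0$ for $k<j$, so that polynomial vanishes at $1,\dots,j-1$.
If $\dim Q<j$, it has degree less than $j-1$ and must be zero.
Then $Q=0$, a contradiction.
\end{proof}

\begin{theorem}
\label{coordinate}
There are homogeneous coordinates on $\PP^n$ in which every exceptional subvariety of $f$ is a coordinate subspace.
\end{theorem}

\begin{proof}
Let $\mathcal L$ be the set of linear subspaces of $V$ that are exceptional for $F$.
It is finite by Theorem~\ref{linear}, contains $0$ and $V$, and is closed under intersection.
Passing to an iterate, assume that all its members are totally invariant.
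Call a family of subspaces {\em split} if some basis of $V$ contains a basis of each member.
We prove that $\mathcal L_W:=\{L\in\mathcal L:W\subseteq L\}$ is split for every $W\in\mathcal L$, by descending induction on $w:=\dim W$.
The case $W=V$ is trivial, and the case $W=0$ is the theorem.

List $\mathcal L_W$ as $L_1=W,L_2,\dots,L_r=V$ in order of nondecreasing dimension.
It suffices to show that, for each $k\geq2$,
\begin{equation}
\label{distributive}
L_k\cap\sum_{i<k}L_i=\sum_{i<k}(L_k\cap L_i).
\end{equation}
Indeed, let $C_1=W$ and let $C_k$ be a complement in $L_k$ of the right-hand side.
The sum of the $C_k$ is direct by~(\ref{distributive}).
Each $L_k\cap L_i$ with $i<k$ occurs before $L_k$ in the list, so by induction on $k$ every $L_k$ is a sum of some of the $C_i$.

Fix $k\geq 2$ and write $L=L_k$.
For $Y\in\mathcal L$, let $K_Y\subseteq\Omega_S^{w+1}$ be the module of forms that restrict to zero on $Y$.
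It is stable by Lemma~\ref{restrict}.
Consider the stable modules
$$M:=K_L+\bigcap_{i<k}K_{L_i}\ \subseteq\ M':=\bigcap_{i<k}K_{L\cap L_i}.$$

We claim that they agree at every point $v\notin W$.
If $v\notin Y$ then $K_Y$ is all of $\Omega^{w+1}_S$ at $v$.
So we may assume that $v\in L$, and discard the $L_i$ that miss $v$.
The remaining subspaces all contain the smallest member of $\mathcal L_W$ through $v$, which is strictly larger than $W$.
By the induction hypothesis they are coordinate subspaces for some basis.
For a coordinate subspace $Y$, the module $K_Y$ is spanned by the monomial forms $x^\gamma dx_J$ that involve a variable vanishing on $Y$, either in $x^\gamma$ or in $dx_J$.
Hence such a form lies in $K_{L\cap L_i}$ exactly when it lies in $K_L$ or in $K_{L_i}$.
The claim follows.

So $M'/M$ is supported on $W$ and has dimension at most $w$.
By Lemma~\ref{graded}, $M=M'$.

Let $\lambda$ be a linear form vanishing on the right-hand side of~(\ref{distributive}), and so in particular on $W$.
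Choose a basis $e_1,\dots,e_w$ of $W$, and linear forms $z_1,\dots,z_w$ on $V$ whose restrictions to $W$ are the dual basis.
The form $\alpha:=d\lambda\wedge dz_1\wedge\dots\wedge dz_w$ lies in $M'=M$ and has degree $w+1$.
So $\alpha=\beta+\beta'$, where $\beta$ and $\beta'$ have constant coefficients, $\beta$ restricts to zero on $L$, and $\beta'$ restricts to zero on every $L_i$ with $i<k$.
For all $v\in V$,
$$\lambda(v)=\alpha(v,e_1,\dots,e_w)=\beta(v,e_1,\dots,e_w)+\beta'(v,e_1,\dots,e_w).$$
Since $W$ is contained in $L$ and in every $L_i$, the first term on the right vanishes for $v\in L$ and the second for $v\in\sum_{i<k}L_i$.
Thus $\lambda$ vanishes on the left-hand side of~(\ref{distributive}), which proves that equality.
\end{proof}

\begin{remark}
In particular, a finite totally invariant subset of $\PP^n$ consists of at most $n+1$ linearly independent points.
Moreover, the points whose preimages fail to equidistribute form a union of coordinate subspaces.
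\end{remark}

\subsection{Toric varieties}

\begin{theorem}
\label{toric}
Suppose $f$ is a polarized endomorphism of a smooth projective toric variety $X$.
Then each exceptional subvariety is carried to the closure of a torus orbit by some automorphism of $X$.
There is one automorphism that does this for all the exceptional hypersurfaces.
\end{theorem}

\begin{proof}
The nef cone of $X$ is polyhedral and strictly convex, and $f^*$ permutes its extremal rays.
Passing to an iterate, assume that it fixes each ray.
As $f^*$ also has an eigenvector in the interior of the cone, it is multiplication by some $q\geq2$ on the free group $\Pic X$.

Let $S=\bigoplus_{L\in\Pic X}H^0(X,L)$ be the Cox ring and let $V=\Spec S$.
By~\cite{Cox}, $S$ is a polynomial ring, and $X$ is the quotient by a torus of the open set $V^\circ\subseteq V$ where some section of an ample bundle is nonzero.
Taking degrees with respect to an ample class gives the variables positive weights.
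Pull-back of sections defines a map $F:V\to V$ that lifts $f$ and multiplies degrees by $q$.
It satisfies $F^{-1}(V^\circ)=V^\circ$, since $f^*$ preserves ampleness.

The map $F$ is finite.
Indeed, $S$ is finite over its subring $\bigoplus_LH^0(X,L^q)=\bigoplus_LH^0(X,L\otimes f_*\OO_X)$.
This subring is a finite $S$-module via $F^*$, because $f_*\OO_X$ embeds in a finite sum of line bundles.

Let $Z$ be exceptional, and assume as we may that it is totally invariant.
Let $Y\subseteq V$ be the closure of its preimage in $V^\circ$.
Every component of $F^{-1}(Y)$ dominates $Y$, and hence meets $V^\circ$.
It follows that $F^{-1}(Y)=Y$.

By Corollary~\ref{cone}, $Y$ is smooth at the origin.
So it is cut out by $\Pic X$-homogeneous elements whose linear parts are independent.
These extend to a homogeneous system of free generators of $S$, and hence a $\Pic X$-graded automorphism of $S$ takes $Y$ to a coordinate subspace.
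Such an automorphism preserves $V^\circ$ and descends to $X$, and coordinate subspaces meeting $V^\circ$ correspond to orbit closures.
For hypersurfaces, the second part of Corollary~\ref{cone} lets us use all their equations at once.
\end{proof}

\appendix

\bigskip
\section{Two lemmas in local algebra}

\noindent
Throughout, $p$ is a point of a normal variety $Y$ of dimension $j\geq1$, with local ring $(R,\mm)$, and $M:=\omega_{Y,p}$.
The completion $\widehat R$ is a normal domain, and it is finite over $\CC[[y_1,\dots,y_j]]$ for any system of parameters $y$.
We write $dy=dy_1\wedge\dots\wedge dy_j$.
We need two standard facts.

\begin{fact}[Skoda's inequality, see~{\cite[Lemma~8.10]{Ko}}]
\label{lct}
Let $z_1,\dots,z_j$ be coordinates at a smooth point $x$ of a variety, and let $\nu$ be a divisorial valuation whose centre contains $x$.
Then $\nu(h)\leq\ord_x(h)\,A_\nu(dz)$ for every nonzero $h\in\OO_x$.
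\end{fact}

\begin{fact}[The Skoda complex, cf.~{\cite[$\S$9.6]{La}}]
\label{skoda}
Let $\mathfrak a=(x_1,\dots,x_n)$ be $\mm$-primary, and let $\pi:\widehat Y\to\Spec R$ be a resolution with $\mathfrak a\OO_{\widehat Y}=\OO_{\widehat Y}(-E)$.
Set $M_k:=H^0(\widehat Y,\omega_{\widehat Y}(-kE))$, so that $M_0=M$.
If $y_1,\dots,y_j$ are general $\CC$-linear combinations of the $x_i$, then they form a system of parameters, and for $k\geq j$ the Koszul differentials give an exact sequence
$$0\to M_{k-j}\to\cdots\to\textstyle\bigwedge^2\CC^j\otimes M_{k-2}\to\CC^j\otimes M_{k-1}\to M_k\to0.$$
In particular $M_{b+j-1}\subseteq\mathfrak a^bM$ for all $b\geq 1$.
\end{fact}

\begin{proof}
The closed fibre of $\pi$ has dimension less than $j$, so the $y_i$ generate $\OO_{\widehat Y}(-E)$ along it, and hence everywhere.
Their Koszul complex on $\widehat Y$ is therefore exact.
Tensor it with $\omega_{\widehat Y}(-kE)$.
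As $-E$ is $\pi$-nef and $k\geq j$, the terms have no higher cohomology, by relative Kawamata-Viehweg vanishing~\cite[Corollary~2.68]{KM}.
So taking global sections preserves exactness.
\end{proof}

A valuation with centre $p$ extends by continuity to $\widehat R$.

\begin{lemma}
\label{integrable}
For each nonzero $u\in\widehat R$ there is $\epsilon>0$ such that $A_\nu(\alpha)\geq\epsilon\,\nu(u)$ for all nonzero $\alpha\in M$ and all divisorial valuations $\nu$ with centre $p$.
\end{lemma}

\begin{proof}
Fix a system of parameters $y$, and shrink $Y$ so that the $y_i$ are regular.
Being integral over $\CC[[y]]$, the element $u$ divides some nonzero $h\in\CC[[y]]$.
Let $c$ be the order of $h$.
Apply Fact~\ref{lct} on affine space to the truncations of $h$ and the valuation $y_*\nu$.
With~(\ref{hurwitz}) this gives
$$\nu(u)\leq\nu(h)\leq c\,A_\nu(dy).$$

Fix a resolution $\widehat Y\to Y$, and let $c'$ bound the multiplicities of the divisor of $dy$ at the points of $\widehat Y$.
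Choose a point in the centre of $\nu$ on $\widehat Y$, and coordinates $z$ there.
Writing $dy=J\,dz$ and using Fact~\ref{lct} again, we get
$$A_\nu(dy)=\nu(J)+A_\nu(dz)\leq(c'+1)A_\nu(dz).$$
Finally $A_\nu(dz)\leq A_\nu(\alpha)$, because $\alpha$ is regular on $\widehat Y$ above $p$.
So we may take $\epsilon=1/((c+1)(c'+1))$.
\end{proof}

\begin{lemma}
\label{criterion}
Suppose $\mathfrak a=(x_1,\dots,x_n)$ is $\mm$-primary and $M$ is generated by the forms $dx_{i_1}\wedge\dots\wedge dx_{i_j}$.
Then $R$ is regular and $\mathfrak a=\mm$.
\end{lemma}

\begin{proof}
We use the notation of Fact~\ref{skoda}.
If a component of $E$ has multiplicity $e$, then each of the given generators vanishes along it to order at least $je-1\geq(j-1)e$.
Hence $M=M_0=M_1=\dots=M_{j-1}$.
The exact sequence for $k=j$ then shows that the Koszul homology of $y$ on $M$ vanishes in positive degrees.
So $y$ is an $M$-regular sequence, and $\widehat M$ is free over $P:=\CC[[y]]$.

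By duality for finite maps, the trace pairing identifies the completed module of $j$-forms regular in codimension one with $\Hom_P(\widehat R,P)$.
Under this identification, $dy$ corresponds to the trace of $\widehat R$ over $P$.
The submodule $\widehat M$ is free and agrees with $\Hom_P(\widehat R,P)$ in codimension one, so they are equal.
As $\widehat R$ is reflexive over $P$, it is free too.
Putting $B:=R/(y)$, we obtain
$$M/(y)M\cong\Hom_\CC(B,\CC),$$
with $dy$ going to the trace form of the finite local $\CC$-algebra $B$.

The trace form vanishes on $\mm B$.
On the other hand, $\mm\cdot\Hom_\CC(B,\CC)$ consists of the functionals that vanish on the socle of $B$.
If $B\neq\CC$ then the socle lies in $\mm B$, and so $dy\in\mm M$.

As $y$ ranges over the general choices, the forms $dy$ have the same $\CC$-span as the given generators of $M$.
By Nakayama's lemma they cannot all lie in $\mm M$.
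So $B=\CC$ for some choice of $y$, which says that $\mm=(y_1,\dots,y_j)\subseteq\mathfrak a$.
\end{proof}

\end{document}
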